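\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\phi{\varphi}
\def\Lw{L_{\omega_1,\omega}}
\def\At{{\bf At}_T}
\def\pcl{{\rm pcl}}
\def\rk{{\rm rk}}
\def\Fin{{\rm Fin}}
\def\Ev{{\rm Ev}}
\def\Od{{\rm Od}}
\def\Spec{{\rm Spec}}
\def\FF{{\mathbb F}_2}
\def\PP{{\mathbb P}}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\Pow{{\cal P}}
\def\bp{\noindent{\bf Proof.}\quad}
\def\ep{\hfill$\Box$\medskip}

\title{Atomic classes with and without\\ models of size continuum}
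\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Near the end of {\em Flatland} \cite{Abbott}, the Square, newly convinced of a third dimension, argues by analogy that there must be a fourth. The Sphere replies that there is no such land. Model theorists have tended to side with the Square: categoricity in $\aleph_1$ yields a model in $\aleph_2$, and one hopes that the ascent goes on. In this paper we find a condition under which it reaches the continuum, and we show that without this condition the Sphere can be right.

Knight \cite{Knight} and Hjorth \cite{Hjorth} showed that the models of a complete sentence of $\Lw$ can stop at any $\aleph_\alpha$ with $\alpha$ countable. Categoricity is known to work against such behavior. Shelah proved that an $\aleph_1$-categorical sentence has a model of size $\aleph_2$ \cite{Sh48,Sh88}. He also proved that if $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$, then a complete sentence that is categorical in every $\aleph_n$ has arbitrarily large models \cite{Sh87}. The examples of Hart and Shelah \cite{HS} show that categoricity can stop at $\aleph_k$, but they too have arbitrarily large models. Whether an $\aleph_1$-categorical sentence can be bounded in size is asked in \cite{BLS24} and again in \cite{Btalk}.

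Baldwin and Laskowski \cite[\S 6.3]{BL} take up a weaker question: must a complete, $\aleph_1$-categorical sentence have a model of size continuum? They develop a Henkin construction for building such models, and their new application is that a {\em pseudominimal} theory with an uncountable atomic model has one of size $2^{\aleph_0}$ \cite[Theorem 6.3.4]{BL}. Later, with Shelah, they introduced a rank for atomic classes, under which pseudominimality means that single elements have rank at most one. They proved that a class with few models in $\aleph_1$ is ranked \cite{BLS25}, and they left open whether every ranked class has a model in the continuum.

We first extend the theorem on pseudominimal theories. A ranked class has {\em extension} if every type over a finite set extends to a type of the same rank over a model.

\begin{ThmA}
Suppose an atomic class has an uncountable model, is ranked, and has extension. Then it has a Borel model of size continuum with an asymptotically similar subset. In particular, this holds for every finitely ranked atomic class with an uncountable model.
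\end{ThmA}

The hypothesis of extension cannot be dropped, and the questions above are settled by one family of examples.

\begin{ThmB}
For each $k<\omega$ there is a complete sentence $\Phi_k$ of $\Lw$ that is categorical in $\aleph_0,\dots,\aleph_k$, has a model of size $\aleph_{k+1}$, and has no larger model. For $k\ge1$ its atomic class is ranked and $\omega$-stable.
\end{ThmB}

Consequently, the statement `every complete, $\aleph_1$-categorical sentence has a model of size continuum' is equivalent to $2^{\aleph_0}\le\aleph_2$. Our last theorem determines all the ways in which a categorical sentence can be bounded. Write $\Spec(\psi)$ for the class of infinite cardinals in which $\psi$ has a model.

\begin{ThmC}
Let $k<\omega$ and let $\psi$ be any sentence of $\Lw$ with a model of size $\aleph_{k+1}$. There is a complete sentence $\Psi$, categorical in $\aleph_0,\dots,\aleph_k$, with $\Spec(\Psi)=\Spec(\psi)$. For $k\ge1$ its atomic class is ranked and $\omega$-stable.
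\end{ThmC}

So Shelah's model in $\aleph_2$ is the only restriction that $\aleph_1$-categoricity places on a spectrum. All three theorems are proved in ZFC. We do not settle Shelah's conjecture \cite{Sh49,Sh522} that a model of size $\aleph_{\omega_1}$ yields one of size continuum, but Theorem~C reduces it to the $\aleph_1$-categorical, $\omega$-stable case.

Section~2 describes the methods and their sources, and Section~3 states the results we quote. Theorem~A is proved in Section~4. Section~5 contains the combinatorics needed for the examples. Theorem~B is proved in Section~6 and Theorem~C in Section~7.

\section{General strategy}

In a model built by the method of \cite{BL}, each finite set $s$ of generators lies in a countable model $M(s)$. The difficulty is to choose the Henkin witnesses for overlapping sets $s$ so that they do not interfere with one another. Given an independence relation on finite sets, one can simply choose each witness independently from everything before it. The resulting configurations are finite versions of Shelah's stable systems, which were put to a similar use in \cite{HruSh}. We obtain the independence relation from the rank by adapting Adler's treatment of thorn-forking \cite{Adler}.

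In the examples, interference is unavoidable. We attach a torsor to each axis-parallel plane of a product $X^d\times\omega$. Choosing one witness from each torsor marks finitely many points on each line, and an axiom requires every point to be marked an odd number of times. If $X$ is large, some point escapes all the marks, so there is no model. If $X$ is small, any two systems of marks differ only by a change of witnesses, so there is just one model.

Torsors over groups of finitely supported functions, and the analysis of a model by choosing a point from each torsor, come from \cite{HS}; see also \cite{BK}. The bound on $X$ is Kuratowski's \cite{Kur}, and the absence of free sets is also used to bound the models of complete sentences in \cite{BKL}. The new feature is the extra direction $\omega$. It spreads the failure of freeness over infinitely many witnesses, so that no single finite tuple reveals it.

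\section{Atomic classes and commitments}

All languages are countable. Throughout, $T$ is a complete first order theory with a countable atomic model $N$, and $\At$ is its class of atomic models. A complete sentence of $\Lw$ determines such a class: expand its countable model by predicates for the orbits of finite tuples, and let $T$ be the theory of the expansion. The models of the sentence then correspond exactly to the members of $\At$ \cite[Chapter 6]{Bcat}. A sentence with no finite models and exactly one countable model is complete.

\subsection{Pseudo-closure and rank}

We assume that $\At$ has an uncountable model, or equivalently that $N$ has a proper elementary submodel. We identify finite tuples with finite sets when convenient and write unions by juxtaposition. We use two standard facts. Tuples of $N$ with the same type are conjugate under an automorphism; and if $M\preceq N$ and $E\subseteq M$ is finite, then some isomorphism from $N$ onto $M$ fixes $E$ pointwise.

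For finite $B\subseteq N$, the {\em pseudo-closure} $\pcl(B)$ is the intersection of all $M\preceq N$ containing $B$. Whether $c\in\pcl(B)$ depends only on the type of $cB$.

\begin{Definition}[\cite{BLS25}]
For finite $B,C\subseteq N$, we always have $\rk(B/C)\ge0$. For $\alpha>0$, $\rk(B/C)\ge\alpha$ if, for every $\beta<\alpha$ and every complete type $r$ over $C$ realized in $N$, there are finite tuples $a,b,c$ such that $a$ realizes $r$,
$$c\subseteq\pcl(BCab),\qquad c\not\subseteq\pcl(Cab),\qquad \rk(B/Cabc)\ge\beta .$$
For $M\preceq N$, $\rk(B/M)$ is the least value of $\rk(B/C)$ for finite $C\subseteq M$. The class $\At$ is {\em ranked} if all ranks are ordinals, and {\em finitely ranked} if all ranks are finite. It has {\em extension} if for all finite $B,C$ there is $M\preceq N$ with $C\subseteq M$ and $\rk(B/M)=\rk(B/C)$.
\end{Definition}

\begin{Fact}[{\cite[Theorem 2.5 and \S 3]{BLS25}}]\label{rankfact}
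\begin{enumerate}
\item If $\At$ has fewer than $2^{\aleph_1}$ models of size $\aleph_1$, then it is ranked.
\item If $\At$ is finitely ranked, then it has extension.
\item If $\pcl$ satisfies exchange, that is, if $T$ is pseudominimal, then single elements have rank at most $1$. Since finite ranks are additive, $\At$ is then finitely ranked.
\end{enumerate}
\end{Fact}

The class $\At$ is {\em $\omega$-stable} if the set $S_{at}(N)$ of types $p$ over $N$ whose realizations $\bar a$ make $N\bar a$ an atomic set is countable.

\begin{Fact}\label{shelah}
\begin{enumerate}
\item {\rm (Shelah \cite{Sh48,Sh88})} An $\aleph_1$-categorical sentence of $\Lw$ has a model of size $\aleph_2$.
\item {\rm (Keisler, Shelah; see \cite[Theorem 18.16]{Bcat})} If $2^{\aleph_0}<2^{\aleph_1}$, then every $\aleph_1$-categorical atomic class is $\omega$-stable.
\end{enumerate}
\end{Fact}

\begin{Lemma}\label{stable}
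Suppose that $\Phi$ is complete and $\aleph_1$-categorical in every forcing extension. Then its atomic class is ranked and $\omega$-stable.
\end{Lemma}

\bp It is ranked by Fact~\ref{rankfact}(1). Collapse $2^{\aleph_0}$ to $\aleph_1$ with countable conditions. No reals are added, so $N$, $T$ and $S_{at}(N)$ are unchanged. As CH holds in the extension, $S_{at}(N)$ is countable there by Fact~\ref{shelah}(2). An enumeration of it is coded by a real, and so lies in the ground model.\ep

\subsection{Commitments}

We recall the part of \cite{BL} that we need. To a finite maximal antichain $A\subseteq2^{<\omega}$ associate the variables
$$Z_A=\{x_a: a\in A\}\cup\{y_{t,i}:t\subseteq A,\ i<\omega\}.$$
The {\em support} of $x_a$ is $\{a\}$ and that of $y_{t,i}$ is $t$. An {\em $A$-commitment} is a satisfiable formula in these variables that mentions every $x_a$ and implies that the $x_a$ are distinct. For $a\in A$, let $A^{*a}$ be the result of replacing $a$ by its two immediate successors. The maps $h_0,h_1:A\to A^{*a}$ send $a$ to these two successors and fix everything else. They act on variables, and hence on formulas, through the indices.

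A set $\PP$ of commitments is {\em sufficiently dense} if every $A$-commitment $\phi\in\PP$ satisfies the following.
\begin{itemize}
\item {\bf Completeness:} Each formula in the variables $Z_A$ is decided by some $A$-commitment in $\PP$ that implies $\phi$.
\item {\bf Henkin witnesses:} Given $\theta(u,\bar z)$ with $\bar z$ from $Z_A$, let $t$ be the union of the supports of $\bar z$. Some $A$-commitment in $\PP$ implies $\phi$ and implies either $\neg\exists u\,\theta(u,\bar z)$ or $\theta(z^*,\bar z)$ for a variable $z^*$ with support contained in $t$.
\item {\bf Splitting:} For each $a\in A$, some $A^{*a}$-commitment in $\PP$ implies $h_0(\phi)\wedge h_1(\phi)$.
\end{itemize}

\begin{Fact}[{\cite[Theorem 5.4]{BL}}]\label{henkin}
If there is a non-empty, sufficiently dense set of commitments, each of which is a complete formula with respect to $T$, then $T$ has a Borel atomic model of size continuum with an asymptotically similar subset.\footnote{A family $\{a_\eta:\eta\in2^\omega\}$ is asymptotically similar if, for each formula $\theta$ and all large $\ell$, whenever $\eta_1,\dots,\eta_n$ have distinct restrictions to $\ell$, the truth of $\theta(a_{\eta_1},\dots,a_{\eta_n})$ depends only on those restrictions. Borel structures are as in \cite[\S 3.4]{BL}.}
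\end{Fact}

\section{Sufficient conditions for atomic models of size continuum}

We prove Theorem~A in two steps. The first shows that any non-trivial independence relation yields a sufficiently dense set of commitments. The second produces such a relation from the rank.

\subsection{Independent systems}

\begin{Definition}
An {\em independence relation} on $N$ is a relation $B\perp_CD$ among finite subsets of $N$ that is invariant under automorphisms and satisfies:
\begin{itemize}
\item {\bf Symmetry:} $B\perp_CD$ if and only if $D\perp_CB$;
\item {\bf Transitivity:} $B\perp_CDE$ if and only if $B\perp_CD$ and $B\perp_{CD}E$;
\item {\bf Existence:} for all $B,C,D$, some conjugate $B'$ of $B$ over $C$ satisfies $B'\perp_CD$.
\end{itemize}
It is {\em non-trivial} if $c\not\perp_\emptyset c$ for some $c\in N$.
\end{Definition}

It follows that $B\perp_CC$ always holds. It also follows that independence is preserved on shrinking either side, on adding part of either side to the base, and on adding part of the base to either side.

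\begin{Theorem}\label{indep}
If $N$ carries a non-trivial independence relation, then $T$ has a Borel atomic model of size continuum with an asymptotically similar subset.
\end{Theorem}

\bp An {\em $A$-system} is a map $f$ into $N$ whose domain is a finite subset of $Z_A$ containing every $x_a$. Below, $\D$ and $\E$ range over non-empty families of subsets of $A$ that are closed under taking subsets. Let $f[\D]$ be the set of values of the variables with support in $\D$, and put $f_\emptyset=f[\{\emptyset\}]$. Call $f$ {\em good} if
\begin{enumerate}[(a)]
\item $f[\D]\perp_{f[\D\cap\E]}f[\E]$ for all $\D,\E$; and
\item $f(x_a)\not\perp_{f_\emptyset}f(x_a)$ for all $a\in A$.
\end{enumerate}
For $a\ne a'$, (a) gives $f(x_a)\perp_{f_\emptyset}f(x_{a'})$, so $f(x_a)\neq f(x_{a'})$ by (b).

Let $\PP$ be the set of commitments $\phi(\bar z)$ that isolate the type of $f(\bar z)$ for some good system $f$ with domain $\bar z$. Such a formula remains in $\PP$ if we conjoin any formula true of $f(\bar z)$. Hence it is enough to verify the density conditions for good systems. Non-triviality gives a good system with the single variable $x_{\langle\rangle}$, so $\PP$ is non-empty.

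\medskip\noindent{\bf Claim.} Suppose $f$ is good, $y$ is a variable with support $t$ outside the domain of $f$, and $e\in N$. Then some conjugate $e'$ of $e$ over $f[\Pow(t)]$ makes $f\cup\{(y,e')\}$ good.

\medskip
Choose $e'$ independent from the range of $f$ over $f[\Pow(t)]$. If $t\notin\D\cup\E$, then (a) is unaffected, so by symmetry assume $t\in\D$. Then $e'\perp_{f[\D]}f[\E]$, and transitivity gives
$$e'f[\D]\perp_{f[\D\cap\E]}f[\E].$$
This is (a) if $t\notin\E$. If $t\in\E$, add $e'$ to the base and then to the right side. Clause (b) is affected only if $t=\emptyset$. In that case $f(x_a)\perp_{f_\emptyset}e'$, so $f(x_a)\perp_{f_\emptyset e'}f(x_a)$ would contradict (b) for $f$ by transitivity. This proves the Claim.

\medskip\noindent{\bf Completeness:} By the Claim, we can enlarge the domain of $f$ to include the variables of any given formula. That formula is then decided.

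\medskip\noindent{\bf Henkin witnesses:} We may assume that $\bar z$ lies in the domain of $f$. If $\theta(u,f(\bar z))$ has no solution, we are done. Otherwise apply the Claim to a solution $e$ and an unused variable $y_{t,i}$. As $f(\bar z)\subseteq f[\Pow(t)]$, $e'$ is also a solution.

\medskip\noindent{\bf Splitting:} Let $\C=\Pow(A\setminus\{a\})$, $C=f[\C]$, and let $R$ be the range of $f$. Choose an automorphism $\sigma$ fixing $C$ pointwise with $\sigma(R)\perp_CR$. Put $f^0=f$ and $f^1=\sigma\circ f$, and define an $A^{*a}$-system $g$ by $g(h_i(z))=f^i(z)$. This is well defined, since $f^0$ and $f^1$ agree on the variables with support in $\C$. Clause (b) for $g$ follows from invariance.

For (a), fix families $\D,\E$ on $A^{*a}$. Let $\D^i=\{t\subseteq A:h_i(t)\in\D\}$, $D_i=f^i[\D^i]$, and $D_*=f[\D\cap\C]$. Thus $g[\D]=D_0D_1$ and $D_*\subseteq D_0\cap D_1\cap C$. Define $E_i$ and $E_*$ from $\E$, and $F_i$ from $\D\cap\E$, in the same way.

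Clause (a) for $f^1$, applied to $\D^1$ and $\E^1\cup\C$, gives $D_1\perp_{F_1D_*}E_1C$. The choice of $\sigma$ gives $D_1\perp_{E_1C}R$. Hence $D_1\perp_{F_1D_*}E_1R$, and so
\begin{equation}\label{one}
D_1\perp_{F_1D_0}E_0E_1 .
\end{equation}
Next, $E_1\perp_{E_*}C$ by (a) for $f^1$, and $E_1\perp_CR$. Hence $E_1\perp_{E_*}R$, and so $D_0\perp_{E_0}E_1$. Since $D_0\perp_{F_0}E_0$ by (a) for $f^0$, we get $D_0\perp_{F_0}E_0E_1$, and so
\begin{equation}\label{two}
D_0\perp_{F_0F_1}E_0E_1 .
\end{equation}
By (\ref{one}), (\ref{two}) and transitivity, $D_0D_1\perp_{F_0F_1}E_0E_1$. Thus $g$ is good, and Fact~\ref{henkin} completes the proof.\ep

\subsection{Ranked classes with extension}

\begin{Definition}
Suppose $C\subseteq M\preceq N$, with $B$ and $C$ finite. Say that $B$ is {\em free from $M$ over $C$} if $\pcl(BD)\cap M\subseteq\pcl(D)$ for every finite $D$ with $C\subseteq D\subseteq M$.
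\end{Definition}

\begin{Lemma}\label{free}
If $C\subseteq M$ and $\rk(B/C)=\rk(B/M)$ is an ordinal, then $B$ is free from $M$ over $C$.
\end{Lemma}

\bp Suppose $C\subseteq D\subseteq M$ and $c\in\pcl(BD)\cap M$, but $c\notin\pcl(D)$. As $M$ is isomorphic to $N$ over $Dc$, there is $M_0\preceq M$ that contains $D$ and omits $c$. Any type over $C$ that is realized in $N$ has a realization $a$ in $M_0$. Then $c\in\pcl(BCaD)\setminus\pcl(CaD)$ and $\rk(B/CaDc)\ge\rk(B/M)$. Hence $\rk(B/C)>\rk(B/M)$, a contradiction.\ep

\begin{Proposition}\label{rankindep}
Suppose $\At$ is ranked and has extension. Put $B\perp_CD$ if $B$ is free over $C$ from some $M\preceq N$ containing $CD$. Then $\perp$ is a non-trivial independence relation.
\end{Proposition}

\bp The relation is clearly invariant. It is preserved on shrinking either side and on adding part of the right side to the base. It is non-trivial, since $c\not\perp_\emptyset c$ for any $c\notin\pcl(\emptyset)$. We check three further properties and then deduce symmetry.

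\medskip\noindent{\bf Enlarging the right side:} If $B\perp_CD$ and $E$ is finite, then $B\perp_CDE'$ for some conjugate $E'$ of $E$ over $CD$. Indeed, choose $E'$ inside the model witnessing $B\perp_CD$.

\medskip\noindent{\bf Existence:} Extension and Lemma~\ref{free} give $B\perp_C\emptyset$. Enlarge the right side to a conjugate of $D$, and apply an automorphism fixing $C$.

\medskip\noindent{\bf Left transitivity:} If $B\perp_CD$ and $E\perp_{CB}D$, then $BE\perp_CD$. To see this, let $M$ and $M'$ witness the two hypotheses. Replacing $M$ by its image under an isomorphism from $N$ onto $M'$ that fixes $BCD$, we may assume $M\preceq M'$. For finite $D'$ with $C\subseteq D'\subseteq M$, we then have
$$\pcl(EBD')\cap M\subseteq\pcl(BD')\cap M\subseteq\pcl(D').$$

\medskip\noindent{\bf Symmetry:} Suppose $B\perp_CD$. We build finite sets $C=K_0\subseteq K_1\subseteq\cdots$ with $K_n\perp_CD$. Given $K_n$, enlarge the right side to find a conjugate $B_n$ of $B$ over $CD$ with $K_n\perp_CDB_n$. Then $B_n\perp_CD$ and $K_n\perp_{CB_n}D$, so $K_nB_n\perp_CD$. Take a consistent formula in one variable over $K_n$. By existence it has a solution $e_n$ with $e_n\perp_{K_nB_n}D$. Put $K_{n+1}=K_nB_ne_n$; then $K_{n+1}\perp_CD$ by left transitivity.

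By bookkeeping, we arrange that $K=\bigcup K_n$ is an elementary submodel of $N$. The rank $\rk(D/K)$ is attained over a finite subset of some $K_n$, so by Lemma~\ref{free}, $D$ is free from $K$ over $K_n$. In particular $D\perp_{K_n}B_n$. Since $K_n\perp_CB_n$, left transitivity gives $D\perp_CB_n$. By invariance, $D\perp_CB$.

\medskip
Finally, {\bf Transitivity} follows from symmetry, left transitivity and the opening remarks.\ep

Theorem~A follows from Proposition~\ref{rankindep}, Theorem~\ref{indep} and Fact~\ref{rankfact}(2). By Fact~\ref{rankfact}(3), it contains the theorem of \cite{BL} on pseudominimal theories.

\section{Partitions of a product via countable sets}

This section is purely combinatorial. Let $I$ be a finite set of {\em directions} and let $\Omega=\prod_{i\in I}Y_i$, where each $Y_i$ is infinite. For $J\subseteq I$, a {\em $J$-flat} is the set of points that agree with a given point outside $J$. It is a {\em line} if $|J|=1$ and a {\em plane} if $|J|=2$. A function from $\Omega$ to an abelian group is {\em $J$-finite} if it has finite support on each $J$-flat. We write `$i$-finite' for `$\{i\}$-finite'.

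Part (1) of the next Proposition is a form of Kuratowski's theorem \cite{Kur}. Part (2) is the source of categoricity. It is in the spirit of Goblot's vanishing theorem for derived limits over $\aleph_m$ \cite{Goblot}, but we give a direct proof.

\begin{Proposition}\label{decomp}
Suppose $|Y_i|\le\aleph_m$ for all $i\in I$.
\begin{enumerate}
\item If $|I|\ge m+2$, then every function $f$ from $\Omega$ to an abelian group can be written as $\sum_{i\in I}f_i$, where $f_i$ is $i$-finite.
\item Suppose $|I|\ge m+3$, each $\nu_i:\Omega\to\FF$ is $i$-finite, and $\sum_{i\in I}\nu_i=0$. Then there are $J$-finite functions $g_J:\Omega\to\FF$, for $J\in[I]^2$, such that $\nu_i=\sum_{J\ni i}g_J$ for every $i$.
\end{enumerate}
\end{Proposition}

The proof uses a device of Davies \cite{Davies}. Suppose $F$ assigns a finite subset of $Y$ to each non-empty finite subset of $Y$. Call $B\subseteq Y$ {\em closed} if $F(s)\subseteq B$ whenever $s\subseteq B$.

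\begin{Lemma}\label{davies}
If $|Y|\le\aleph_m$, then there are a well-ordered sequence of countable sets $C_\alpha\subseteq Y$ and closed sets $B_{\alpha,1},\dots,B_{\alpha,m}$ such that, for every non-empty finite $s\subseteq Y$:
\begin{enumerate}
\item $s\subseteq C_\alpha$ for some $\alpha$; and
\item for each $\alpha$, $s\subseteq C_\beta$ for some $\beta<\alpha$ if and only if $s\subseteq B_{\alpha,t}$ for some $t$.
\end{enumerate}
\end{Lemma}

\bp We use induction on $m$. For $m=0$, take the single set $C_0=Y$. For $m+1$, write $Y$ as the union of a continuous chain $\langle Y^\xi:\xi<\omega_{m+1}\rangle$ of closed sets of size at most $\aleph_m$, with $Y^0=\emptyset$. Apply the inductive hypothesis to each $Y^{\xi+1}$ and concatenate the sequences. The non-empty finite sets covered before the $\xi$th block are exactly those contained in $Y^\xi$. So it suffices to add $Y^\xi$ to the list of closed sets for each term of that block.\ep

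\noindent{\bf Proof of Proposition~\ref{decomp}.}\quad We treat both parts together, putting $\nu_i=0$ in part (1). Let $Y=\bigcup Y_i$. Let $F(s)$ consist of all $z_i$, where $\nu_i(z)=1$ and the coordinates of $z$ other than the $i$th lie in $s$. This set is finite. Apply Lemma~\ref{davies}, and fix injections $e_\alpha:C_\alpha\to\omega$.

Given $z\in\Omega$, let $\alpha=\alpha(z)$ be least such that $C_\alpha$ contains all coordinates of $z$. For $1\le t\le m$ put
$$O_t(z)=\{i\in I:z_i\notin B_{\alpha,t}\}.$$
These sets are non-empty by the minimality of $\alpha$. Choose $i^*$ maximizing $e_\alpha(z_i)$, and choose $i^{**}$ maximizing it among $i\neq i^*$. Put $O_0(z)=\{i^*\}$ if $\nu_{i^*}(z)=0$, and $O_0(z)=\{i^*,i^{**}\}$ otherwise. Since each $B_{\alpha,t}$ is closed, for all $t\le m$ we have
\begin{equation}\label{single}
O_t(z)=\{i\}\quad\Longrightarrow\quad\nu_i(z)=0 .
\end{equation}
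Say that $J\subseteq I$ is {\em available at $z$} if it contains none of $O_0(z),\dots,O_m(z)$.

\medskip\noindent{\bf Claim.} Each $J$-flat has only finitely many points at which $J$ is available.

\medskip
Let $z$ be such a point, $\alpha=\alpha(z)$, and $s=\{z_i:i\notin J\}$. The set $s$ is non-empty and depends only on the flat. It is contained in $C_\alpha$ and in no $B_{\alpha,t}$, so $\alpha$ is the least index with $s\subseteq C_\alpha$. Thus $\alpha$ also depends only on the flat, and so does the finite set
$$s'=\{y\in C_\alpha:e_\alpha(y)\le\max e_\alpha[s]\}.$$
As $O_0(z)\not\subseteq J$, either all coordinates of $z$ lie in $s'$, or $\nu_{i^*}(z)=1$ and all coordinates but the $i^*$th lie in $s'$. In both cases all coordinates of $z$ lie in $s'\cup F(s')$. This proves the Claim.

\medskip
For (1), at most $m+1$ singletons are unavailable at $z$, so we can choose an available $\{i(z)\}$. Let $f_i(z)=f(z)$ if $i=i(z)$, and $f_i(z)=0$ otherwise. By the Claim, $f_i$ is $i$-finite.

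For (2), fix $z$. Let $R$ be the set of $i$ such that $\{i\}$ is one of the $O_t(z)$, and let $r=|R|$. The available pairs form a graph on $I\setminus R$. It is obtained from a complete graph on at least $m+3-r$ vertices by deleting at most $m+1-r$ edges, and so it is connected. The set $\{i:\nu_i(z)=1\}$ has even size, and it avoids $R$ by (\ref{single}). Match its elements in pairs and join each pair by a path in the graph. Let $g_J(z)$ be the number of these paths that use the edge $J$, modulo $2$. Then $\sum_{J\ni i}g_J(z)=\nu_i(z)$, and $g_J$ is $J$-finite by the Claim.\ep

For upper bounds we use the other half of Kuratowski's argument. Let $X_1,\dots,X_n$ be sets with $|X_i|=\aleph_i$, and read $\forall^*x_i$ as `for all but fewer than $\aleph_i$ elements $x_i$ of $X_i$'. A property holds for {\em almost all} points of $X_1\times\dots\times X_n$ if it holds when quantified by $\forall^*x_n\cdots\forall^*x_1$. We use the same phrase for products of consecutive factors, always with the largest factor outermost. In each case we obtain a proper, countably complete filter.

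\begin{Lemma}\label{almost}
Suppose $|X|\ge\aleph_n$, and fix $X_i\subseteq X$ with $|X_i|=\aleph_i$ for $1\le i\le n$. Let $\mu_1,\dots,\mu_n,\mu_*$ be functions from $X^n\times\omega$ to $\FF$, where $*$ is the direction of $\omega$ and each $\mu_i$ is $i$-finite. Then for almost all $x\in X_1\times\dots\times X_n$ there is $l<\omega$ such that all $n+1$ functions vanish at $(x,l)$.
\end{Lemma}

\bp For $i\ne *$, let $S_i=\{x:\mu_i(x,l)=1\hbox{ for some }l\}$. It meets each line in direction $i$ in a countable set. Fix $x_{i+1},\dots,x_n$. There are at most $\aleph_{i-1}$ choices of $x_1,\dots,x_{i-1}$, so at most $\aleph_{i-1}$ values of $x_i$ occur in a point of $S_i\cap\prod X_j$ with these later coordinates. Hence almost every $x$ lies outside all the $S_i$. For such an $x$, choose $l$ with $\mu_*(x,l)=0$.\ep

\section{Applications I -- Must a categorical sentence have a model in the continuum?}

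We now construct the sentences of Theorem~B. Write $\Fin(S)$ for the group of finite subsets of $S$, identified with the finitely supported functions from $S$ to $\FF$. A {\em torsor} over an abelian group $H$ is a non-empty set $W$ with a difference map $W^2\to H$ such that
$$w''-w=(w''-w')+(w'-w)$$
and such that $w'\mapsto w'-w$ is a bijection from $W$ onto $H$ for each $w$.

\begin{Definition}\label{phik}
Fix $k<\omega$ and put $d=k+2$. A model of $\Phi_k$ has an infinite set $X$ and a copy of $\omega$. Put $\Omega=X^d\times\omega$, with directions $I=\{1,\dots,d,*\}$. The rest of the model is as follows.
\begin{itemize}
\item {\bf Planes:} For each plane $\pi\subseteq\Omega$ there is a torsor $W_\pi$ over $\Fin(\pi)$. A {\em frame} on a line or a point is a choice of $w_\pi\in W_\pi$ for each plane $\pi$ containing it.
\item {\bf Lines:} To each frame $F=(w_\pi)$ on a line $L$ is assigned a set $\mu(F)\in\Fin(L)$. If $F'=(w'_\pi)$ is another frame on $L$, then
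$$\mu(F')=\mu(F)+\sum_{\pi\supseteq L}(w'_\pi-w_\pi){\restriction}L .$$
\item {\bf Parity:} If $F$ is a frame on a point $z$, and $F_L$ is its restriction to a frame on the line $L$, then $\sum_{L\ni z}\mu(F_L)(z)=1$.
\end{itemize}
\end{Definition}

This is expressed by a sentence of $\Lw$. The universe is the disjoint union of $X$, $\omega$ and the torsors. Constants name all the elements of $\omega$. Predicates and functions give, for each element of a torsor, the directions and the fixed coordinates of its plane. There are relations for `$z\in w'-w$' and `$z\in\mu(F)$', and finiteness is expressed by countable disjunctions. Every model has cardinality $|X|$.

A {\em section} of a model is a choice of $w^0_\pi\in W_\pi$ for every plane $\pi$. It gives a frame $F^0_L$ on each line $L$. Put $\mu_i(z)=\mu(F^0_L)(z)$, where $L$ is the line through $z$ in direction $i$. Then
\begin{equation}\label{pres}
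\hbox{each $\mu_i:\Omega\to\FF$ is $i$-finite,}\qquad\hbox{and}\qquad\sum_{i\in I}\mu_i=1 .
\end{equation}
We call any family $(\mu_i)$ satisfying (\ref{pres}) a {\em presentation} on $X$.

\begin{Lemma}\label{sections}
\begin{enumerate}
\item Every presentation comes from a section of some model, and that model is unique up to isomorphism.
\item Suppose $(\mu_i)$ comes from a section of $M$, and $g_J:\Omega\to\FF$ is $J$-finite for each $J\in[I]^2$. Then $(\mu_i+\sum_{J\ni i}g_J)$ comes from another section of $M$.
\end{enumerate}
\end{Lemma}

\bp (1) Let $W_\pi$ be a copy of $\Fin(\pi)$. For a frame $F=(w_\pi)$ on a line $L$ in direction $i$, put
$$\mu(F)=\mu_i{\restriction}L+\sum_{\pi\supseteq L}w_\pi{\restriction}L .$$
{\bf Lines} is immediate. {\bf Parity} holds because each plane through $z$ contains exactly two of the lines through $z$. The zero section gives $(\mu_i)$. Conversely, given any model with a section that yields $(\mu_i)$, the maps $w\mapsto w-w^0_\pi$ form an isomorphism onto this one.

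(2) For each $J$-flat $\pi$, replace $w^0_\pi$ by the element $w$ with $w-w^0_\pi=g_J{\restriction}\pi$.\ep

\noindent{\bf Proof of Theorem~B.}\quad There are $k+3$ directions. We consider three ranges for the size of $X$.

\medskip\noindent{\bf Existence:} If $|X|\le\aleph_{k+1}$, then Proposition~\ref{decomp}(1), applied to the constant function $1$, gives a presentation on $X$ and hence a model.

\medskip\noindent{\bf Categoricity:} Suppose $M$ and $M'$ have the same size, which is at most $\aleph_k$. We may assume that they have the same set $X$. Choose sections, with presentations $(\mu_i)$ and $(\mu'_i)$. The functions $\nu_i=\mu_i+\mu_i'$ are $i$-finite and sum to zero. By Proposition~\ref{decomp}(2) and Lemma~\ref{sections}(2), some section of $M$ has presentation $(\mu'_i)$. So $M\cong M'$. In particular, $\Phi_k$ is complete.

\medskip\noindent{\bf Non-existence:} If $|X|\ge\aleph_{k+2}=\aleph_d$, then by Lemma~\ref{almost} there is no presentation on $X$, and hence no model.

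\medskip
These arguments are carried out in ZFC and so apply in every forcing extension. For $k\ge1$, Lemma~\ref{stable} therefore shows that the class is ranked and $\omega$-stable.\ep

\begin{Corollary}
The following are equivalent:
\begin{enumerate}
\item every complete, $\aleph_1$-categorical sentence of $\Lw$ has a model of size continuum;
\item $2^{\aleph_0}\le\aleph_2$.
\end{enumerate}
\end{Corollary}

\bp If (2) fails, then $\Phi_1$ refutes (1). If (2) holds, then (1) follows from Fact~\ref{shelah}(1) and the downward L\"owenheim--Skolem theorem.\ep

\begin{Remark}
Whatever the size of the continuum, the atomic class of $\Phi_1$ has no non-empty, sufficiently dense set of complete commitments. Such a set would remain sufficiently dense after forcing $2^{\aleph_0}\ge\aleph_3$, and Fact~\ref{henkin} would then contradict Theorem~B. By Section~4, this ranked class fails extension and carries no non-trivial independence relation.
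\end{Remark}

\section{Applications II -- Categorical sentences with a prescribed spectrum}

To prove Theorem~C, we hide a model of an arbitrary sentence inside a structure like those of Section~6. We first replace the sentence by a combinatorial problem with binary constraints. The constant $1$ in {\bf Parity} is then replaced by a bit that records whether a constraint is violated.

\subsection{Selection problems}

Given a sequence $\langle r_j:j<\omega\rangle$ of natural numbers and a set $X$, let
$$V(X)=\{(j,\bar x):j<\omega,\ \bar x\in X^{r_j}\}.$$
Given a set $\Gamma(X)\subseteq(V(X)\times\omega)^2$ of {\em conflicts}, a {\em selection} on $X$ is a function $c:V(X)\to\omega$ such that $(v,c(v),v',c(v'))\notin\Gamma(X)$ for all $v,v'\in V(X)$.

\begin{Lemma}\label{selection}
For every sentence $\psi$ of $\Lw$ there are $\langle r_j\rangle$ and sets $\Gamma(X)$, for infinite $X$, such that:
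\begin{enumerate}[(a)]
\item whether $((j,\bar x),a,(j',\bar x'),a')$ is a conflict depends only on $j,a,j',a'$ and the equalities among the entries of $\bar x\bar x'$;
\item $(v,a,v,a')$ is a conflict whenever $a\ne a'$; and
\item $\psi$ has a model of size $|X|$ if and only if there is a selection on $X$.
\end{enumerate}
\end{Lemma}

\bp By Chang's reduction \cite[Chapter 6]{Bcat} and Skolemization, the models of $\psi$ are the reducts of those models of a universal theory $T'$, in a larger countable language, that omit each of countably many non-empty quantifier-free partial types. A {\em task} in the variables $y_1,\dots,y_r$ is a set of formulas of one of two kinds:
\begin{itemize}
\item for quantifier-free $\chi_1(\bar y),\dots,\chi_n(\bar y)$, the set of the $2^n$ conjunctions that contain each $\chi_i$ or its negation;
\item for one of the types $\Delta$ and a tuple of terms $\bar\tau(\bar y)$ of the appropriate length, the set $\{\neg\delta(\bar\tau(\bar y)):\delta\in\Delta\}$.
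\end{itemize}
There are countably many tasks. Let the $j$th have $r_j$ variables, and list it, with repetitions if necessary, as $\{\theta_{j,a}:a<\omega\}$. Regard the elements of $X$ as new constants, and let $T'_X$ be $T'$ together with the statements that they are distinct. For $v=(j,\bar x)$, write $\theta_{v,a}$ for the sentence $\theta_{j,a}(\bar x)$. Declare $(v,a,v',a')$ to be a conflict if $\theta_{v,a}\wedge\theta_{v',a'}$ is inconsistent with $T'_X$, or if $v=v'$ and $a\ne a'$. Then (b) holds, and (a) holds by compactness.

If $\psi$ has a model with universe $X$, expand it to a model of $T'$ omitting the types. Choosing $c(v)$ so that $\theta_{v,c(v)}$ is true gives a selection.

Conversely, let $c$ be a selection and put $\Sigma=\{\theta_{v,c(v)}:v\in V(X)\}$. Any two members of $\Sigma$ are jointly consistent with $T'_X$. Given finitely many members of $\Sigma$, a task of the first kind supplies a member of $\Sigma$ that decides them all, and it must decide each of them positively. Hence $T'_X\cup\Sigma$ has a model. The substructure generated by $X$ has size $|X|$ and satisfies $T'$. It omits the types because of the tasks of the second kind.\ep

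\subsection{Hiding a selection}

Fix $\psi$, the data of Lemma~\ref{selection}, and $k<\omega$, and put $d=k+2$. Let $\Ev$ be the subgroup of $\Fin(\omega)$ consisting of the sets of even size, and let $\Od$ be its other coset. For $B\in\Fin(\omega)$, let $B^a\in\FF$ be $1$ exactly when $a\in B$. For a line $\ell\subseteq X^d$, let $H_\ell$ be the group of finitely supported functions from $\ell$ to $\Ev$.

We now take $\Omega=X^d\times X^d\times\omega$, with points $z=(p,q,n)$ and directions $I=P\cup Q\cup\{*\}$. A plane is {\em mixed} if it has one direction in $P$ and one in $Q$. It then has the form $\pi=\ell\times\ell'\times\{n\}$ for lines $\ell,\ell'\subseteq X^d$. For $s\in H_\ell$ and $t\in H_{\ell'}$, let $s^a\otimes t^{a'}\in\Fin(\pi)$ be the function $(p,q,n)\mapsto s(p)^a\,t(q)^{a'}$.

\begin{Definition}
A model of $\psi^{[k]}$ has an infinite set $X$ and a copy of $\omega$. For each $v\in V(X)$ it has:
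\begin{itemize}
\item {\bf Values:} For each line $\ell\subseteq X^d$, a torsor $U_{v,\ell}$ over $H_\ell$. For each $p\in X^d$ and each choice $\bar u$ of $u_\ell\in U_{v,\ell}$ for the $d$ lines $\ell$ through $p$, a set $\beta(v,p,\bar u)\in\Od$, subject to
$$\beta(v,p,\bar u')=\beta(v,p,\bar u)+\sum_{\ell\ni p}(u'_\ell-u_\ell)(p).$$
\end{itemize}
For each conflict $\gamma=(v,a,v',a')$ it has a separate copy of the following.
\begin{itemize}
\item {\bf Planes:} For each plane $\pi\subseteq\Omega$, a non-empty set $W_\pi$ with a difference map into $\Fin(\pi)$. If $\pi$ is not mixed, $W_\pi$ is a torsor. If $\pi=\ell\times\ell'\times\{n\}$ is mixed, there are maps $s:W_\pi\to U_{v,\ell}$ and $t:W_\pi\to U_{v',\ell'}$ such that
\begin{multline}\label{twist}
w''-w=(w''-w')+(w'-w)\\ +(s(w'')-s(w'))^a\otimes(t(w')-t(w))^{a'},
\end{multline}
and for each $w$ the map $w'\mapsto(s(w'),t(w'),w'-w)$ is a bijection from $W_\pi$ onto $U_{v,\ell}\times U_{v',\ell'}\times\Fin(\pi)$.

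A {\em frame} $F$ on a line or a point is a choice of $w_\pi\in W_\pi$ for each plane $\pi$ containing it, such that for mixed $\pi=\ell\times\ell'\times\{n\}$, $s(w_\pi)$ depends only on $\ell$ and $t(w_\pi)$ depends only on $\ell'$. We denote these elements by $s_\ell(F)$ and $t_{\ell'}(F)$, and their families by $\bar s(F)$ and $\bar t(F)$.

\item {\bf Lines:} For each frame $F$ on a line $L$, a set $\mu(F)\in\Fin(L)$, subject to
$$\mu(F')=\mu(F)+\sum_{\pi\supseteq L}(w'_\pi-w_\pi){\restriction}L+\varepsilon .$$
Here $\varepsilon=0$ if $L$ has direction $*$. If $L=\ell\times\{q\}\times\{n\}$, then
$$\varepsilon(p,q,n)=(s_\ell(F')-s_\ell(F))(p)^a\cdot\beta(v',q,\bar t(F))^{a'}.$$
If $L=\{p\}\times\ell'\times\{n\}$, then
$$\varepsilon(p,q,n)=\beta(v,p,\bar s(F'))^a\cdot(t_{\ell'}(F')-t_{\ell'}(F))(q)^{a'}.$$

\item {\bf Parity:} For each frame $F$ on a point $z=(p,q,n)$,
$$\sum_{L\ni z}\mu(F_L)(z)=\beta(v,p,\bar s(F))^a\cdot\beta(v',q,\bar t(F))^{a'}.$$
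\end{itemize}
\end{Definition}

Each of the sets $U_{v,\ell}$ and $W_\pi$ is specified by one of countably many labels together with a finite tuple from $X\cup\omega$. By Lemma~\ref{selection}(a), the tuples that specify conflicts are definable in $\Lw$. So $\psi^{[k]}$ can be written as a sentence of $\Lw$, just as $\Phi_k$ was. Again, every model has cardinality $|X|$.

A {\em section} chooses $u^0_{v,\ell}\in U_{v,\ell}$ for all $v$ and $\ell$, and then chooses $w^0_\pi\in W_\pi$ for every conflict and every plane. For mixed planes we require $s(w^0_\pi)=u^0_{v,\ell}$ and $t(w^0_\pi)=u^0_{v',\ell'}$. By {\bf Planes}, any choice of the $u^0_{v,\ell}$ extends to a section. Evaluating $\beta$ and $\mu$ at a section gives functions $\beta_v:X^d\to\Od$ and $i$-finite functions $\mu_{\gamma,i}:\Omega\to\FF$ such that, for each conflict $\gamma=(v,a,v',a')$,
\begin{equation}\label{pres2}
\sum_{i\in I}\mu_{\gamma,i}(p,q,n)=\beta_v(p)^a\cdot\beta_{v'}(q)^{a'} .
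\end{equation}
A {\em presentation} on $X$ now means any such pair of families $(\beta,\mu)$.

\begin{Lemma}\label{sections2}
\begin{enumerate}
\item Every presentation comes from a section of some model of $\psi^{[k]}$, and that model is unique up to isomorphism.
\item By changing the section, we can add to each $\beta_v$ any sum $\sum_if_{v,i}$ of $i$-finite functions $f_{v,i}:X^d\to\Ev$. (This may also change $\mu$.)
\item By changing the section, we can keep $\beta$ fixed and add $\sum_{J\ni i}g_{\gamma,J}$ to each $\mu_{\gamma,i}$, for any $J$-finite functions $g_{\gamma,J}:\Omega\to\FF$.
\end{enumerate}
\end{Lemma}

\bp (1) Let $U_{v,\ell}$ be a copy of $H_\ell$, and put $\beta(v,p,\bar u)=\beta_v(p)+\sum_\ell u_\ell(p)$. Fix a conflict $\gamma=(v,a,v',a')$. If $\pi$ is not mixed, let $W_\pi$ be a copy of $\Fin(\pi)$. If $\pi$ is mixed, let $W_\pi$ consist of the triples $w=(s,t,\zeta)$ in $H_\ell\times H_{\ell'}\times\Fin(\pi)$, with the obvious maps $s,t$ and with
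\begin{equation}\label{diff}
w'-w=\zeta'+\zeta+(s'+s)^a\otimes t^{a'} .
\end{equation}
The bijection required in {\bf Planes} is clear, and (\ref{twist}) holds because
$$(s''+s)^a\otimes t^{a'}+(s''+s')^a\otimes (t')^{a'}+(s'+s)^a\otimes t^{a'}=(s''+s')^a\otimes(t'+t)^{a'} .$$

To define $\mu$, consider a frame $F$ on a line through $z=(p,q,n)$, or on $z$ itself. Put $b_1=\beta_v(p)^a$ and $b_2=\beta_{v'}(q)^{a'}$. Let $\zeta_J$ be the value at $z$ of the $\Fin(\pi)$-component of $w_\pi$, where $\pi$ is the $J$-flat through $z$. For $i\in P$ let $\xi_i=s_\ell(F)(p)^a$, where $\ell$ is the line through $p$ in direction $i$. For $j\in Q$ let $\eta_j=t_{\ell'}(F)(q)^{a'}$, where $\ell'$ is the line through $q$ in direction $j$. Put $\xi=\sum_i\xi_i$ and $\eta=\sum_j\eta_j$. (We use these symbols only when $F$ determines them.) For a frame on a line in direction $i$, define
\begin{equation}\label{mu}
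\mu(F)(z)=\mu_{\gamma,i}(z)+\sum_{J\ni i}\zeta_J+
\begin{cases}
\xi_i\,b_2 & \hbox{if } i\in P,\\
\eta_i\,(b_1+\xi) & \hbox{if } i\in Q,\\
0&\hbox{if } i=*.
\end{cases}
\end{equation}
Each term has finite support on the line.

To verify {\bf Lines}, use primes for the quantities attached to $F'$. The terms $\mu_{\gamma,i}(z)$, $\zeta_J$ and $\zeta_J'$ agree on the two sides, which settles direction $*$. For a direction $i\in P$, what remains is the identity
$$(\xi_i'+\xi_i)\,b_2=(\xi_i'+\xi_i)\,\eta+(\xi_i'+\xi_i)(b_2+\eta).$$
For a direction $j\in Q$, it is the identity
$$\eta_j'(b_1+\xi')+\eta_j(b_1+\xi)=(\xi'+\xi)\,\eta_j+(b_1+\xi')(\eta_j'+\eta_j).$$
In each case the first term on the right comes from (\ref{diff}) and the second is $\varepsilon$. For {\bf Parity}, sum (\ref{mu}) over $i\in I$. Each $\zeta_J$ occurs twice, so by (\ref{pres2}) the sum is
$$b_1b_2+\xi b_2+\eta(b_1+\xi)=(b_1+\xi)(b_2+\eta),$$
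as required. The zero section yields the given presentation.

For uniqueness, take any model with a section that yields $(\beta,\mu)$. Send $u\in U_{v,\ell}$ to $u-u^0_{v,\ell}$. Send $w\in W_\pi$ to $w-w^0_\pi$ if $\pi$ is not mixed, and to
$$(s(w)-u^0_{v,\ell},\ t(w)-u^0_{v',\ell'},\ w-w^0_\pi)$$
if it is. These maps are bijections, and they preserve $\beta$ by {\bf Values}. Equation (\ref{twist}), applied to $w^0_\pi,w,w'$, gives (\ref{diff}). {\bf Lines}, applied with the frame of the section in the role of $F$, gives (\ref{mu}). So we have an isomorphism onto the model just built.

(2) For each line $\ell$ in direction $i$, translate $u^0_{v,\ell}$ by $f_{v,i}{\restriction}\ell$. Then extend these choices to a section.

(3) Keep the $u^0_{v,\ell}$. For each $J$-flat $\pi$, replace $w^0_\pi$ by the element $w$ that satisfies $w-w^0_\pi=g_{\gamma,J}{\restriction}\pi$ and, if $\pi$ is mixed, has the same images under $s$ and $t$. Then $\varepsilon=0$ in {\bf Lines}.\ep

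\begin{Theorem}\label{hide}
The sentence $\psi^{[k]}$ is complete and categorical in $\aleph_0,\dots,\aleph_k$, and
$$\Spec(\psi^{[k]})=\Spec(\psi)\cup\{\aleph_0,\dots,\aleph_{2k+3}\}.$$
For $k\ge1$ its atomic class is ranked and $\omega$-stable.
\end{Theorem}

\bp The product $X^d$ has $k+2$ directions, and $\Omega$ has $2k+5$.

\medskip\noindent{\bf Existence:} If $|X|\le\aleph_{2k+3}$, choose the $\beta_v$ arbitrarily and solve (\ref{pres2}) by Proposition~\ref{decomp}(1). If $\psi$ has a model of size $|X|$, take a selection $c$ on $X$, and put $\beta_v(p)=\{c(v)\}$ and $\mu_{\gamma,i}=0$. Then (\ref{pres2}) holds because $c$ has no conflicts. In either case Lemma~\ref{sections2}(1) gives a model of size $|X|$.

\medskip\noindent{\bf Categoricity:} Let $M$ and $M'$ have the same set $X$, of size at most $\aleph_k$, and choose sections with presentations $(\beta,\mu)$ and $(\beta',\mu')$. Each $\beta_v+\beta_v'$ maps $X^d$ into $\Ev$. By Proposition~\ref{decomp}(1) and Lemma~\ref{sections2}(2), we can change the section of $M$ so that $\beta=\beta'$. By (\ref{pres2}), we then have $\sum_i(\mu_{\gamma,i}+\mu'_{\gamma,i})=0$ for each $\gamma$. By Proposition~\ref{decomp}(2) and Lemma~\ref{sections2}(3), a further change makes $\mu=\mu'$ as well. So $M\cong M'$. Completeness follows, as does the last assertion of the theorem, by Lemma~\ref{stable}.

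\medskip\noindent{\bf Recovering a selection:} Suppose there is a model with $|X|\ge\aleph_{2k+4}=\aleph_{2d}$, and let $(\beta,\mu)$ be a presentation of it. Choose $X_i\subseteq X$ of size $\aleph_i$ for $1\le i\le2d$. Let $p$ range over $X_1\times\dots\times X_d$ and $q$ over $X_{d+1}\times\dots\times X_{2d}$. By Lemma~\ref{almost} and (\ref{pres2}), every conflict $(v,a,v',a')$ satisfies:
\begin{quotation}
\noindent $(\dagger)$\quad For almost all $q$, for almost all $p$, either $a\notin\beta_v(p)$ or $a'\notin\beta_{v'}(q)$.
\end{quotation}
Fix $v$, and apply $(\dagger)$ to the countably many conflicts $(v,a,v,a')$ with $a\ne a'$. By countable completeness, for almost all $q$, for almost all $p$, every element of $\beta_v(p)$ equals every element of $\beta_v(q)$. Both sets have odd size and so are non-empty. Hence they are the same singleton. As the filter on the $p$'s is proper, this singleton does not depend on $q$; call it $\{c(v)\}$. Thus $\beta_v(p)=\{c(v)\}$ for almost all $p$, and $\beta_v(q)=\{c(v)\}$ for almost all $q$.

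If $(v,c(v),v',c(v'))$ were a conflict, this would contradict $(\dagger)$. So $c$ is a selection on $X$, and by Lemma~\ref{selection}(c), $\psi$ has a model of size $|X|$.\ep

\subsection{Which spectra occur?}

\noindent{\bf Proof of Theorem~C.}\quad By the downward L\"owenheim--Skolem theorem, $\Spec(\psi)$ is an initial segment of the infinite cardinals. If it contains $\aleph_{2k+3}$, take $\Psi=\psi^{[k]}$. Otherwise it has a largest element $\aleph_{m+1}$, where $k\le m<\omega$, and we take $\Psi=\Phi_m$.\ep

\begin{Corollary}\label{spectra}
\begin{enumerate}
\item The spectra of complete, $\aleph_1$-categorical sentences of $\Lw$ are exactly the spectra of sentences of $\Lw$ that contain $\aleph_2$.
\item For $2\le\alpha<\omega_1$, some complete, $\aleph_1$-categorical, $\omega$-stable sentence has a model of size $\aleph_\alpha$ and no larger model. The Hanf number for such sentences is $\beth_{\omega_1}$.
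\item Every non-empty spectrum is the spectrum of a complete sentence.
\item If every complete, $\aleph_1$-categorical, $\omega$-stable sentence with a model of size $\aleph_{\omega_1}$ has a model of size continuum, then the same is true of every sentence of $\Lw$.
\end{enumerate}
\end{Corollary}

\bp Parts (1) and (4) follow from Theorem~C with $k=1$, together with Fact~\ref{shelah}(1). For (2), apply Theorem~C to the sentences of \cite{Hjorth} that characterize $\aleph_\alpha$, and to Morley's sentences \cite{Morley} showing that the Hanf number of $\Lw$ is $\beth_{\omega_1}$. For (3), use Theorem~C with $k=0$ if the spectrum contains $\aleph_1$, and the Scott sentence of $(\omega,<)$ if it does not.\ep

\begin{Remark}
Sinapova and Souldatos \cite{SS} ask for a complete sentence whose spectrum is bounded and has no largest element. Theorem~C, applied to the disjunction of the $\Phi_k$, gives an $\aleph_1$-categorical one, with spectrum $\{\aleph_n:n<\omega\}$.
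\end{Remark}

\begin{Remark}
The finite $k$ in Theorems~B and~C cannot be replaced by $\omega$ in ZFC. By the theorem of \cite{Sh87} quoted in the Introduction, it is consistent that every complete sentence that is categorical in all the $\aleph_n$ has arbitrarily large models.
\end{Remark}

\end{document}
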